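# Faster Classical Sampling of Clifford+T Circuits Using Unbiased Amplitude Estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop faster classical algorithms for sampling the output of a quantum circuit made of Clifford gates and $t$ T gates. Up to polynomial factors, the best known running times are about $2^{0.39t}$ for exponentially accurate sampling and $2^{0.22844\ldots t}/\delta^2$ for total variation error $\delta$. We improve both. Our first sampler has expected time $2^{0.2753t}$ and depends only polylogarithmically on $1/\delta$. For all but a $\delta$ fraction of the values of a short random seed, it is exact on every circuit of the given size. Our second sampler has worst-case time $2^{0.22831t}/\delta$, which is exponentially below the stabilizer extent. Both replace exact amplitudes with unbiased estimates.

## 1 Introduction

Clifford+T circuits are the standard instruction set of fault-tolerant quantum computing. Clifford gates can be simulated efficiently, so the cost of classical simulation is usually measured against the number $t$ of T gates. The basic task is to do what the quantum computer does, namely to draw a sample from the output distribution.

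Existing samplers follow one of two routes. The first computes amplitudes exactly, at a cost set by the *stabilizer rank* of $t$ magic states. The best exponent we know of is just under $0.39$ (Tang et al., 2026). The second replaces the output state with a sparse approximation, at a cost set by the *stabilizer extent* $\cos(\pi/8)^{-2t}=2^{0.22844\ldots t}$ times $\delta^{-2}$. To our knowledge this exponent has not been lowered since Bravyi and Gosset (2016). Moreover, the second route loses its advantage once $\delta<2^{-0.081t}$. This leaves two questions. Can a sampler be exponentially accurate without paying for exact amplitudes? And is the extent a barrier to approximate sampling?

We answer both for worst-case circuits. The table omits factors polynomial in the circuit size and in $\log(1/\delta)$.

| Task | Previous time | This paper |
|---|---|---|
| Error $\delta=2^{-\mathrm{poly}(t)}$ | $2^{0.39t}$ | $2^{0.2753t}$ in expectation (Theorem 1) |
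| Error $\delta$ | $2^{0.22844\ldots t}/\delta^2$ | $2^{0.22831t}/\delta$ (Theorem 2) |

Our starting point is that a sampler only needs to flip coins with the right bias. An unbiased estimate of a probability does this as well as the probability itself, provided the estimate lies in $[0,1]$. The obstacle is that Monte Carlo amplitude estimates contain rare, very large terms of either sign. We remove these with a branching procedure guided by the entanglement of a stabilizer state. When the entanglement is too low for branching to help, the amplitude can be computed exactly at low cost. For approximate sampling, unbiasedness cancels the first-order error, and we beat the extent by evaluating many stabilizer terms at once.

The results have limits. The first sampler is exact only when its seed is good, and we cannot check this efficiently, so it is not a zero-error algorithm. The gain in the second exponent is numerically small. Its interest is that the extent is not optimal.

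**Literature.** Rank-based simulation goes back to Bravyi, Smith and Smolin (2016), and Qassim, Pashayan and Gosset (2021) obtained the exponent $0.3963$. Extent-based sampling was extended by Bravyi et al. (2019) and refined by Seddon et al. (2021) and Kocia (2021), all with the same exponent. We take from Bravyi and Gosset (2016) the decomposition (1) below and the idea of randomizing gadget outcomes. Our outer loop is the gate-by-gate method of Bravyi, Gosset and Liu (2022), with one update per T gate as in Koch (2026).

Monte Carlo amplitude estimates appear in Qassim, Wallman and Emerson (2019) and Pashayan et al. (2022). Kuyanov and Kissinger (2026) exploit low cut-rank for exact simulation. Recent algorithms are subexponential in the *total* number of gates (arXiv:2612.34699, Section 8.3), but that number can be nearly quadratic in $t$ or larger.

Using unbiased estimates in place of probabilities is the pseudo-marginal principle (Beaumont, 2003; Andrieu and Roberts, 2009). Our resampling step combines the two-coin method of Gonçalves, Łatuszyński and Roberts (2017) with the squeeze methods of Devroye (1986) and Łatuszyński et al. (2011). We also use random paths in trees (Knuth, 1975), random shifts (Cranley and Patterson, 1976), the union bound over inputs of Adleman (1978), and the triangle reduction of Williams (2005).

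**Outline.** Section 2 reduces sampling to a sequence of binary choices. Section 3 presents the high-precision sampler, and Section 4 the approximate sampler. Section 5 concludes. Appendix A contains all proofs.

## 2 Framework

We first express amplitudes as overlaps with stabilizer states. Then we describe the outer loop and a subroutine shared by both samplers.

### 2.1 Circuits and stabilizer vectors

The input is an $n$-qubit circuit $U$ made of Clifford gates and $t\ge1$ gates $T^{\pm1}$. The target is $p(y)=|\langle y|U|0^n\rangle|^2$. Algorithms have random-access memory and fair coins. The notation $O^*(\cdot)$ hides factors polynomial in the circuit size and in $\log(1/\delta)$. Put
$$\nu=\cos\tfrac\pi8,\qquad \tau=\tan\tfrac\pi8=\sqrt2-1,\qquad \kappa=2\tau=\frac1{\sqrt2\,\nu^2},\qquad \xi=\nu^{-2}.$$
Write $|\tilde0\rangle=|0\rangle$ and $|\tilde1\rangle=|+\rangle$, and let $|\tilde x\rangle$ be the corresponding product state for a bit string $x$. The magic state is
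$$|h\rangle=\cos\tfrac\pi8|0\rangle+\sin\tfrac\pi8|1\rangle=\frac{|\tilde0\rangle+|\tilde1\rangle}{2\nu}.\tag{1}$$

Commuting the Clifford gates to the start of the circuit gives $U|0^n\rangle=R_t\cdots R_1\psi_0$ up to a phase. Here $\psi_0$ is a stabilizer state and $R_j=e^{i\pi P_j/8}$ for a Hermitian Pauli operator $P_j$. We call $(\psi_0,P_1,\dots,P_t)$ a *normal form*. It has a description of length $\mathrm{poly}(n,t)$.

A *stabilizer vector* is a nonzero multiple of a stabilizer state. The vector
$$\Gamma=\sum_{z\in\{0,1\}^t}|z\rangle\otimes(iP_t)^{z_t}\cdots(iP_1)^{z_1}\psi_0$$
is one, because controlled-$iP_j$ gates are Clifford. Let $\Phi_y=(I\otimes\langle y|)\Gamma$, a vector on $t$ qubits. The amplitudes of $\psi=R_t\cdots R_1\psi_0$ are
$$\psi(y)=\langle h^{\otimes t}|\Phi_y\rangle.\tag{2}$$
More generally, contracting $\Gamma$ with $a=\bigotimes_j(\cos\alpha_j|0\rangle+\sin\alpha_j|1\rangle)$ applies the unitaries $e^{i\alpha_jP_j}$ to $\psi_0$. Hence
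$$\sum_y|\langle a|\Phi_y\rangle|^2=1\quad\text{for every real product unit vector }a.\tag{3}$$

The *group* $G$ of a stabilizer vector is its stabilizer group with signs ignored, viewed as a vector space over $\mathbb F_2$. Let $G_E$ be the subgroup supported in a set $E$ of qubits. Qubit $j$ is a *product qubit* if $G_{\{j\}}$ is nontrivial. We use two standard facts (Aaronson and Gottesman, 2004; Bravyi et al., 2019).

* **(F1)** Clifford gates, projections onto Pauli eigenstates and amplitudes of stabilizer vectors can be computed in polynomial time, including the phase.
* **(F2)** Project qubit $j$ onto an eigenstate of a Pauli operator $B$ and discard it. If the result is nonzero, it is a stabilizer vector. Its group consists of the elements of $G$ whose $j$th factor is $I$ or $B$, with that factor deleted. If $j$ is not a product qubit, the norm is multiplied by $1/\sqrt2$.

By (F2), all nonzero $\Phi_y$ have the same group. Amplitudes and squared norms lie in $\mathbb Q(e^{i\pi/8})$, so we compute with them exactly. Uniform random variables are generated bit by bit as needed.

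### 2.2 Sampling one rotation at a time

Let $\psi_j=R_j\cdots R_1\psi_0$. We draw $y$ from $|\psi_0|^2$ in polynomial time and update it for $j=1,\dots,t$.

If $P_j$ is diagonal, no update is needed. Otherwise $P_j$ partitions the strings into pairs $\{y,y'\}$, and $R_j$ preserves the span of each pair. The mass of a pair,
$$\mu=|\psi_j(y)|^2+|\psi_j(y')|^2,$$
is therefore the same under $\psi_{j-1}$ and $\psi_j$. So it suffices to solve the following problem.

> Given a pair drawn with probability $\mu$, return $y$ with probability $|\psi_j(y)|^2/\mu$ and $y'$ otherwise.

Setting $P_{j+1}=\dots=P_t=I$ turns $\psi$ into $\psi_j$ up to a global phase. We thus drop the index $j$ and use (2) at every step.

### 2.3 Evaluating many terms at once

The next result lets us sum over $s$ qubits exactly, with a cost that is added to the length of a list rather than multiplied by it.

**Lemma 1.** *Let $\Phi$ be a stabilizer vector and $D$ a set of $s$ of its qubits. Fix a Pauli eigenbasis on each other qubit, and let $\mathcal L$ be a list of vectors $|z\rangle$ from the resulting product basis. All the numbers $(\langle z|\otimes\langle h^{\otimes s}|)\Phi$, $z\in\mathcal L$, can be computed in total time $O^*(2^s+|\mathcal L|)$.*

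*Proof.* See Appendix A.1.

## 3 High-precision sampling

We now construct an amplitude estimate that is both unbiased and surely close to the truth. We then use it to carry out the update in Section 2.2 exactly.

### 3.1 A branching tree

Call a set $D$ *free* if $G_D$ is trivial. Equivalently, the reduced state on $D$ is maximally mixed. A *node* is a pair $(\Phi,D)$, where $\Phi$ is a stabilizer vector on $m$ qubits and $D$ is free. Necessarily $m\ge2|D|$, and we call the node *balanced* if $m=2|D|$. Its *value* is $\langle h^{\otimes m}|\Phi\rangle$, and its *weight* is
$$W=\|\Phi\|\,\nu^m\kappa^{|D|}.$$

To *reduce* a node, contract every product qubit with $\langle h|$, and then enlarge $D$ greedily to a maximal free set. The overlap of $|h\rangle$ with a one-qubit stabilizer state is nonzero and has modulus at most $\nu$. Reduction therefore preserves the value and does not increase the weight.

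To *branch* on qubit $j$, form the two vectors $\langle\tilde x|_j\Phi/(2\nu)$, $x\in\{0,1\}$. By (1), their values add up to the value of $\Phi$.

**Lemma 2.** *For a reduced node with $m\ge1$, we can choose a branching qubit and free sets for the two children so that both children have weight at most $W/2$. If the node is not balanced, one child has weight at most $\tau W$. The choices take polynomial time and depend only on $G$ and $D$.*

*Proof.* See Appendix A.2.

For $\Phi_y\ne0$, we build a binary tree. Its root is the reduction of $(\Phi_y,\varnothing)$. We branch as in Lemma 2 and reduce each child, until $m=0$. All choices depend only on groups, so the shape of the tree and the qubits removed along each path do not depend on $y$.

For a node $v$, write $e_v$ for its depth, $\Phi_v(y)$ for its vector and $W_v(y)$ for its weight. The last two are set to zero if $\Phi_y=0$. Let $d$ be the size of the free set at the root, which we denote by $o$.

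**Lemma 3.** *The amplitude $\psi(y)$ can be computed exactly in time $O^*(2^d)$.*

*Proof.* See Appendix A.3.

This handles small $d$. For large $d$ the root has small weight, and few nodes are heavy. To state this, let $\mathcal B$ be the set of balanced nodes with no balanced proper ancestor. Fix $\theta=0.885$, which satisfies $2^{-\theta}+\tau^\theta<1$. For a vector on $m$ qubits, define
$$q(\Phi)=\nu^{-2m}2^{-m}\sum_{x\in\{0,1\}^m}|\langle\tilde x|\Phi\rangle|^2.$$
For a function $f$ of $y$, write $\|f\|_2^2=\sum_yf(y)^2$.

**Lemma 4.**

1. *For each $y$ and $b>0$, the number of nodes of weight greater than $b$ is at most*
$$(t+1)\big(W_o(y)/b\big)^\theta+2\sum_{v\in\mathcal B}W_v(y)/b.$$
2. *We have*
$$\sum_yq(\Phi_y)=\xi^t,\qquad \|W_o\|_2\le(\sqrt2\nu)^t\kappa^d,\qquad \sum_{v\in\mathcal B}\|W_v\|_2\le2^{t/4}.$$

*Proof.* See Appendix A.4.

### 3.2 Unbiased amplitude estimate

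Given a node $v$ and $x\in\{0,1\}^t$, walk down from $v$, using successive bits of $x$ to choose children. If the walk reaches a leaf after $i$ steps, let $Z_v(x)$ be $2^i$ times the value of that leaf. For uniform $x$, the mean of $Z_v(x)$ is the value of $v$. Each step at least halves the weight, and the weight of a leaf is the modulus of its value. Hence $|Z_v(x)|\le W_v$ for every $x$.

The *seed* is a polynomial of degree less than $K$ over $\mathbb F_{2^t}$, where $K$ is even. For a uniform seed, its values $x_1,\dots,x_{2^t}\in\{0,1\}^t$ are uniform and $K$-wise independent.

Given $y$, a tolerance $r$ and a shift $u\in\{0,1\}^t$, we compute an estimate $\hat A(y,r,u)$. It is zero if $\Phi_y=0$, and is otherwise defined as follows.

1. Put $b=r/(32K^2)$. Starting from the root, repeatedly replace each internal node of weight greater than $b$ by its children. The remaining nodes of weight greater than $b$ are leaves. Let $A_0$ be their total value, and let $\mathcal F$ be the set of the other remaining nodes.
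2. For $N=1,2,4,\dots$, assign $N_v=\lceil N2^{-e_v}\rceil$ indices $i$ to each $v\in\mathcal F$, with no index shared. For an index $i$ of $v$, put $Y_i(u)=Z_v(x_i\oplus u)/N_v$. Stop at the first $N$ for which $\sum_i|Y_i(0)|^2<32K^2b^2$.
3. Return $A_0+\sum_iY_i(u)$.

By Kraft's inequality, at most $N+|\mathcal F|$ indices are needed. If this number ever exceeds $2^t$, we instead return $\psi(y)$, computed from the $2^t$ terms of (2).

Let $L=n+t$ and $r_\ell=2^{-\ell}$, and define
$$c_y(r)=1+\frac{q(\Phi_y)}{r^2}+\Big(\frac{W_o(y)}r\Big)^\theta+\sum_{v\in\mathcal B}\frac{W_v(y)}r.$$

**Proposition 1.** *For a suitable $K=\mathrm{poly}(n,t,\log(1/\delta))$, all but a fraction $\min(\delta,2^{-t})$ of the seeds are good in the following sense. For every normal form with parameters $n,t$, every $y$ and every $r\in\{r_0,\dots,r_{L-1}\}$:*

1. *The average of $\hat A(y,r,u)$ over $u$ is $\psi(y)$.*
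2. *$|\hat A(y,r,u)-\psi(y)|\le r$ for every $u$.*
3. *The estimate takes time $O^*(c_y(r))$.*

*For every seed, the estimate takes time $O^*(2^t)$.*

*Proof.* See Appendix A.5.

The seed thus provides accuracy and the shift provides unbiasedness. Because the stopping rule ignores the shift, choosing $N$ from the data causes no bias.

### 3.3 Exact resampling

Let $\ell(y)$ be the least $\ell<L$ with $|\hat A(y,r_\ell,0)|\ge4r_\ell$, and put $\ell(y)=L$ if there is none. If $\ell(y)<L$, draw independent uniform shifts $u,u'$ and set
$$X_y=\operatorname{Re}\Big[\hat A(y,r_{\ell(y)},u)\,\overline{\hat A(y,r_{\ell(y)},u')}\Big].$$
If $\ell(y)=L$, set $X_y=|\psi(y)|^2$, computed by brute force. Appendix A.6 shows that, for a good seed,
$$\mathbb EX_y=|\psi(y)|^2,\qquad 0\le X_y\le121\,r_{\ell(y)}^2.\tag{4}$$

We now update a pair $\{y,y'\}$. If $d\le0.2753t$, we compute both amplitudes by Lemma 3 and flip the required coin. Otherwise we find $\ell_0=\min(\ell(y),\ell(y'))$ by testing levels in increasing order. If $\ell_0<L$, we run up to $20t$ independent rounds of the following form.

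1. Choose $w\in\{y,y'\}$ uniformly, and draw $\Upsilon$ uniformly from $[0,121r_{\ell_0}^2]$.
2. For $\ell=\ell_0,\ell_0+1,\dots$, do the following. If $\Upsilon>121r_\ell^2$, the round fails. Otherwise test whether $\ell=\ell(w)$, and if so go to step 3.
3. Draw $X_w$. Return $w$ if $\Upsilon\le X_w$. Otherwise the round fails.

If $\ell_0=L$ or all rounds fail, we compute both amplitudes by brute force and flip the required coin. Should both vanish, which requires a bad seed, we keep the current string.

**Theorem 1.** *Fix $n$, $t$ and $\delta\in(0,1)$. The sampler above uses a seed of $\mathrm{poly}(n,t,\log(1/\delta))$ bits and has the following properties.*

1. *For all but a $\delta$ fraction of the seeds, and simultaneously for all $n$-qubit circuits with $t$ T gates, its output has distribution exactly $p$ and its expected running time is $O^*(2^{0.2753t})$.*
2. *With a uniformly random seed, its output is within total variation distance $\delta$ of $p$ and its expected running time is $O^*(2^{0.2753t})$.*

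*Proof.* See Appendix A.6.

Part 1 gives exact sampling with polynomial-length advice that does not depend on the circuit. Part 2 needs no advice, and any $\delta=2^{-\mathrm{poly}(t)}$ costs only a polynomial factor. Tiny amplitudes cause no slowdown because each further level costs at most four times as much, and is reached a quarter as often.

## 4 Approximate sampling below the extent

We next give up exactness in return for a smaller exponent and a worst-case time bound.

### 4.1 Estimates from a trial vector

Let $\Theta$ be a real vector on $t$ qubits with fidelity $F=\langle\Theta|h^{\otimes t}\rangle^2/\|\Theta\|^2>0$. For $x\in\{0,1\}^t$, let $\mathsf H^x$ apply a Hadamard gate to each qubit $j$ with $x_j=1$. For uniform $x$, we estimate $\psi(y)$ by
$$\Omega_x(y)=\frac{\langle\Theta|\mathsf H^x|\Phi_y\rangle}{\langle\Theta|h^{\otimes t}\rangle}.$$

At each update, we estimate the two amplitudes by averaging over $\lceil8t/(F\delta)\rceil$ fresh values of $x$. We then flip the coin of Section 2.2 as if these averages were exact, using a fair coin if both vanish.

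**Proposition 2.** *Suppose $\langle\Theta|\Phi\rangle$ can be computed in time $O^*(C)$ for every stabilizer vector $\Phi$. Then this procedure samples within total variation distance $\delta$ of $p$ in worst-case time $O^*(C/(F\delta))$.*

*Proof.* See Appendix A.7.

The choice $\Theta=|0^t\rangle$ gives $O^*(\xi^t/\delta)$. This already improves the $\delta^{-2}$ dependence in Bravyi, Gosset and Liu (2022).

### 4.2 Trial vectors that beat the extent

Let $\Delta_{m,w}$ be the sum of all $m$-bit basis vectors of Hamming weight $w$. When $w/m$ is small, the number of terms in this sum is large relative to the loss of overlap in each term. Evaluating the terms in bulk then produces a net gain. We use $\Delta_{m,w}\otimes h^{\otimes(t-m)}$ with Lemma 1, and $\Delta_{m,w}^{\otimes3}$ with fast matrix multiplication.

**Theorem 2.** *Every circuit with $t$ T gates can be sampled within total variation distance $\delta$ in worst-case time $O^*(2^{0.22831t}/\delta)$. If the matrix multiplication exponent satisfies $\omega\le9/4$, the time improves to $O^*(2^{0.22814t}/\delta)$.*

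*Proof.* See Appendix A.8.

The first bound is unconditional, and it is exponentially smaller than $\xi^t=2^{0.228446\ldots t}$. The hypothesis of the second is the main result of the preprint OpenAI (2026).

Bravyi et al. (2019, Proposition 3) show that a combination of the states $|\tilde x\rangle$ with fidelity $F$ needs at least $F\xi^t$ terms. This does not conflict with Theorem 2, since we do not pay for each term separately.

## 5 Conclusion

Samplers for Clifford+T circuits have relied either on exact amplitudes or on accurate approximations of the output state. Unbiased estimates are cheaper than both. They lower the exponent of high-precision sampling from about $0.39$ to $0.2753$, and they take approximate sampling below the stabilizer extent.

Three questions remain open. First, we do not know whether the seed in Theorem 1 can be constructed deterministically. Second, it would be useful to close the gap between our two exponents. The bottleneck is the case $d\approx0.275t$, since the variance and the balanced nodes cost only $\xi^t$ and $2^{t/4}$. Third, any trial vector with a better ratio $C/F$ would immediately improve Theorem 2.

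## Appendix A: Proofs

### A.1 Proof of Lemma 1

By (F2), the nonzero vectors $\Phi^z=(\langle z|\otimes I)\Phi$ share one group. Find a Clifford circuit $V$ on $D$ that maps this group to the diagonal Pauli operators. Then $V\Phi^z=c_z|u_z\rangle$ for a scalar $c_z$ and a string $u_z$, both computable by (F1).

Compute and store the vector $V|h^{\otimes s}\rangle$, which takes time $O^*(2^s)$. Each number
$$\langle h^{\otimes s}|\Phi^z\rangle=c_z\overline{\langle u_z|V|h^{\otimes s}\rangle}$$
now takes polynomial time and one lookup. ∎

### A.2 Proof of Lemma 2

A reduced node has no product qubit. By (F2), each child therefore has norm $\|\Phi\|/(2\sqrt2\nu)=\nu\tau\|\Phi\|$. A child whose free set has size $|D|$ has weight $\tau W$. A child whose free set has size $|D|-1$ has weight $\tau W/\kappa=W/2$.

Suppose $m=2|D|$. Branch on any $j\in D$. By (F2), an element of a child's group supported in $D\setminus\{j\}$ comes from $G_D$, so it is trivial. Thus $D\setminus\{j\}$ is free for both children.

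Suppose $m>2|D|$. For $j\notin D$, the group $G_{D\cup\{j\}}$ is nontrivial because $D$ is maximal. Taking the $j$th factor is injective on this group because $D$ is free. Its dimension is therefore one or two.

Assume the dimension is two for every $j\notin D$. Then $G$ contains elements $X_j\otimes Q_j$ and $Z_j\otimes Q_j'$ with $Q_j,Q_j'$ supported in $D$. Since $G$ is commutative, $Q_j$ and $Q'_j$ anticommute, while operators belonging to different $j$ commute. The $|D|$ qubits of $D$ carry at most $|D|$ such pairs. So $m-|D|\le|D|$, a contradiction.

Hence for some $j\notin D$ the group $G_{D\cup\{j\}}$ has a single generator $P\otimes Q$, with $P$ acting on $j$. Here $Q\ne I$, because $j$ is not a product qubit. Branch on $j$. The children are projections onto eigenstates of $B=Z$ and $B=X$. By (F2):

* If $B\neq P$, then $D$ remains free.
* If $B=P$, the only nontrivial element supported in $D$ is $Q$. Removing one qubit of its support from $D$ gives a free set.

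The second case occurs for at most one child. All the choices above are made by linear algebra on $G$. ∎

### A.3 Proof of Lemma 3

The case $\Phi_y=0$ is trivial. Otherwise let $(\Phi,D)$ be the root, on $m$ qubits. By maximality and freeness of $D$, each $j\notin D$ has a stabilizer $B_j\otimes Q_j$ of $\Phi$. Here $B_j\ne I$ acts on $j$, and $Q_j$ is a signed Hermitian Pauli operator on $D$.

Expand $\Phi=\sum_z|z\rangle\otimes\Phi^z$ in the product eigenbasis of the $B_j$. Then $Q_j\Phi^z=(-1)^{z_j}\Phi^z$ for all $j\notin D$. Vectors $\Phi^z$ with distinct $z$ are therefore orthogonal, so at most $2^d$ of them are nonzero.

The corresponding $z$ are the possible outcomes of a Pauli measurement on $\Phi$. They form an affine space, which we find by Gaussian elimination. Lemma 1 now evaluates
$$\psi(y)=\sum_z\langle h^{\otimes(m-d)}|z\rangle\langle h^{\otimes d}|\Phi^z\rangle$$
in time $O^*(2^d)$. ∎

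### A.4 Proof of Lemma 4

*Part 1.* At an unbalanced node of weight $W$, the $\theta$th powers of the children's weights sum to at most $(2^{-\theta}+\tau^\theta)W^\theta\le W^\theta$. Consider the nodes at a given depth that have no balanced proper ancestor. By induction, their weights satisfy $\sum W^\theta\le W_o^\theta$. At most $(W_o/b)^\theta$ of them can have weight greater than $b$, and there are at most $t+1$ depths.

Every other node lies below some $v\in\mathcal B$. A node $i$ levels below $v$ has weight at most $2^{-i}W_v$. So at most $2W_v/b$ nodes below $v$ have weight greater than $b$.

*Part 2.* The first identity follows from (3).

Let $v$ have $m$ qubits, depth $e$ and a free set of size $k$. Then $\Phi_v(y)=(2\nu)^{-e}(\langle a_v|\otimes I)\Phi_y$, where $a_v$ is a product of the states $|0\rangle,|+\rangle,|h\rangle$ that does not depend on $y$. Apply (3) to $a_v\otimes|z\rangle$ and sum over $z\in\{0,1\}^m$. This gives $\sum_y\|\Phi_v(y)\|^2=(2\nu)^{-2e}2^m$, and hence
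$$\|W_v\|_2=(2\nu)^{-e}(\sqrt2\nu)^m\kappa^k.$$
At the root $e=0$, $k=d$ and $m\le t$. Since $\sqrt2\nu>1$, the second bound follows.

At a balanced node, $k=m/2$ and $m\le t-e$. Using $2\nu^2\kappa=\sqrt2$ and $2^{1/4}\nu>1$, we obtain
$$\|W_v\|_2=(2\nu)^{-e}2^{m/4}\le2^{t/4}(2^{5/4}\nu)^{-e}\le2^{t/4}2^{-e}.$$
No node of $\mathcal B$ is an ancestor of another, so Kraft's inequality gives the third bound. ∎

### A.5 Proof of Proposition 1

*Second moments.* The function $q$ is a nonnegative quadratic form. For each qubit $j$ it satisfies
$$q(\Phi)=\tfrac12\sum_{x\in\{0,1\}}q\big(\langle\tilde x|_j\Phi/\nu\big).$$
By (1) and convexity, contracting a qubit with $\langle h|$ does not increase $q$. The same identity shows that $q$ at a node is at least twice the sum of $q$ over its two children.

Induction then gives $\mathbb E|Z_v|^2\le q(\Phi_v)$ and $\sum_{v\in\mathcal F}2^{e_v}q(\Phi_v)\le q(\Phi_y)$. For a fixed $N$, it follows that
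$$V:=\sum_i\mathbb E|Y_i|^2=\sum_{v\in\mathcal F}\frac{\mathbb E|Z_v|^2}{N_v}\le\frac{q(\Phi_y)}N,\qquad |Y_i|\le b.\tag{5}$$
These expectations use uniform arguments in $Z_v$, so $V$ does not depend on the seed or the shift.

*Concentration.* We use the moment method for $K$-wise independent variables (cf. Bellare and Rompel, 1994). Fix $u$ and let the seed be uniform. Put $\zeta_i=Y_i(u)-\mathbb EY_i$ and $\sigma=2\max(\sqrt V,b)$. Then $\sum_i\mathbb E|\zeta_i|^k\le V(2b)^{k-2}\le\sigma^k$ for every $k\ge2$.

Expand $\mathbb E|\sum_i\zeta_i|^K$. Terms in which some index occurs exactly once vanish. Group the others according to the partition of the $K$ positions into sets of equal indices. There are at most $K^K$ partitions, and each contributes at most $\sigma^K$. By Markov's inequality, with probability at least $1-2^{-K}$,
$$\Big|\sum_i\big(Y_i(u)-\mathbb EY_i\big)\Big|\le4K\max(\sqrt V,b).\tag{6}$$
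The variables $|Y_i(0)|^2$ are bounded by $b^2$, and their second moments sum to at most $b^2V$. The same argument gives, with probability at least $1-2^{-K}$,
$$\Big|\sum_i|Y_i(0)|^2-V\Big|\le4Kb\max(\sqrt V,b).\tag{7}$$

There are $2^{\mathrm{poly}(n,t)}$ choices of the normal form, $y$, $r$, $u$ and a value of $N$ with $N+|\mathcal F|\le2^t$. Take $K=\mathrm{poly}(n,t)+O(\log(1/\delta))$ large enough. By a union bound, (6) and (7) hold for all these choices, except on a fraction $\min(\delta,2^{-t})$ of the seeds. Fix a seed for which they hold.

*The three claims.* Claims 1 and 2 are trivial when the exact amplitude is returned. Otherwise, $N$ does not depend on $u$, and each $x_i\oplus u$ is uniform when $u$ is. This proves claim 1.

If $\sqrt V\ge8Kb$, then (7) gives $\sum_i|Y_i(0)|^2\ge V/2\ge32K^2b^2$, so the loop does not stop. When it stops, we therefore have $\sqrt V<8Kb$. By (6), the error is at most $32K^2b=r$. This proves claim 2.

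If $N\ge q(\Phi_y)/b^2$, then (5) and (7) give $\sum_i|Y_i(0)|^2\le(1+4K)b^2$, so the loop stops. Thus $N\le1+2q(\Phi_y)/b^2$ throughout. The number of nodes visited in step 1 is at most one plus twice the count in Lemma 4(1). Brute force is used only if $2^t<N+|\mathcal F|$. Since $r/b$ is polynomial, claim 3 follows.

Finally, the tree has at most $2^{t+1}$ nodes and at most $2^t$ indices are used for each $N$. This gives the time bound for an arbitrary seed. ∎

### A.6 Proof of Theorem 1

Fix a good seed.

*Proof of (4).* Since $|\hat A(y,r_0,0)|\le2$, we have $\ell(y)\ge1$. The test fails at level $\ell(y)-1$, so
$$|\psi(y)|<5r_{\ell(y)-1}=10r_{\ell(y)}.\tag{8}$$
This proves (4) when $\ell(y)=L$.

If $\ell(y)<L$, then also $|\psi(y)|\ge3r_{\ell(y)}$. The two estimates defining $X_y$ are then $\psi(y)(1+\eta)$ and $\psi(y)(1+\eta')$, with $|\eta|,|\eta'|\le1/3$. Thus
$$X_y\ge|\psi(y)|^2\big(1-\tfrac23-\tfrac19\big)\ge0.$$
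By (8), each estimate has modulus at most $11r_{\ell(y)}$. The estimates are independent and unbiased, so $\mathbb EX_y=|\psi(y)|^2$.

*Exactness.* If a round fails in step 2 at level $\ell\le\ell(w)$, then $\Upsilon>121r_\ell^2\ge X_w$, so it would also have failed in step 3. By (4), a round therefore returns a given $w\in\{y,y'\}$ with probability $|\psi(w)|^2/(242r_{\ell_0}^2)$.

Conditional on success, the round returns $w$ with probability $|\psi(w)|^2/\mu$. The branches that compute both amplitudes have the same law. Every update is thus exact, and by Section 2.2 the output has distribution $p$.

*Cost for a given pair.* If $d\le0.2753t$, Lemma 3 gives the required bound. Assume from now on that $d>0.2753t$, and put $c=c_y+c_{y'}$. This function is decreasing and satisfies $c(r/2)\le4c(r)$.

Finding $\ell_0$ costs $O^*(c(r_{\ell_0}))$. A round does work at level $\ell$ with probability at most $4^{\ell_0-\ell}$. That work costs $O^*(4^{\ell-\ell_0}c(r_{\ell_0}))$ if $\ell<L$, and $O^*(2^t)$ if $\ell=L$.

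If $\ell_0<L$, then $\mu\ge9r_{\ell_0}^2$, so each round succeeds with probability at least $9/242$. All $20t$ rounds then fail with probability at most $2^{-t}$.

Including the case $\ell_0=L$, the expected cost is $O^*(c(r_{\ell_0})+2^t4^{\ell_0-L})$. By (8), $\mu<200r_{\ell_0}^2$. The expected cost is therefore
$$O^*\big(c(\sqrt\mu)+2^t4^{-L}/\mu\big).\tag{9}$$

*Averaging over pairs.* Each pair occurs with probability $\mu$. For $f\ge0$ and $0<\beta\le2$, Jensen's inequality gives
$$\mathbb E\,\frac{f(y)^\beta+f(y')^\beta}{\mu^{\beta/2}}\le2\Big(\mathbb E\,\frac{f(y)^2+f(y')^2}\mu\Big)^{\beta/2}\le2\|f\|_2^\beta.$$
Apply this to each term of $c$, and note that $\mathbb E(1/\mu)\le2^n$. By Lemma 4(2), the expectation of (9) is
$$O^*\Big(\xi^t+\big((\sqrt2\nu)^t\kappa^d\big)^\theta+2^{t/4}\Big).$$
Now $\log_2(\sqrt2\nu)<0.38578$ and $\log_2(1/\kappa)>0.27155$. The exponent per T gate of the middle term is at most
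$$0.885\,(0.38578-0.27155\cdot0.2753)<0.2753.$$
The other two terms are smaller. Summing over the $t$ updates proves part 1.

Bad seeds have probability at most $\min(\delta,2^{-t})$, and each leads to expected time $O^*(2^t)$. They add at most $\delta$ to the total variation error and $O^*(1)$ to the expected time. This proves part 2. ∎

### A.7 Proof of Proposition 2

*Mean.* The state $|h\rangle$ is the $+1$ eigenvector of the Hadamard gate. So $\mathbb E_x\mathsf H^x=(|h\rangle\langle h|)^{\otimes t}$, and $\mathbb E_x\Omega_x(y)=\psi(y)$.

*Second moment.* For a real vector $\Theta$ on $t$ qubits, put
$$\Lambda_t\Theta=\sum_z\Theta(z)(iP_t)^{z_t}\cdots(iP_1)^{z_1}\psi_0.$$
We claim that $\mathbb E_x\|\Lambda_t\mathsf H^x\Theta\|^2=\|\Theta\|^2$. This is clear for $t=0$.

For the induction step, write $\Theta=\Theta_0\otimes|0\rangle+\Theta_1\otimes|1\rangle$. Fix the first $t-1$ bits $x'$ of $x$, and put $v_a=\Lambda_{t-1}\mathsf H^{x'}\Theta_a$. Then
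$$\Lambda_t\mathsf H^x\Theta=\begin{cases}v_0+iP_tv_1,&x_t=0,\\ e^{i\pi P_t/4}(v_0-iP_tv_1),&x_t=1.\end{cases}$$
By the parallelogram law, the two squared norms average to $\|v_0\|^2+\|v_1\|^2$. The claim follows.

Since $\langle\Theta|\mathsf H^x|\Phi_y\rangle=\langle y|\Lambda_t\mathsf H^x\Theta\rangle$, we conclude that
$$\sum_y\mathbb E_x|\Omega_x(y)|^2=1/F.\tag{10}$$

*Bias of one coin.* For $v\in\mathbb C^2$, let $f(v)=|v_1|^2/\|v\|^2$, with $f(0)=1/2$. We show that if $\mathbb E\hat v=v\ne0$, then
$$|\mathbb Ef(\hat v)-f(v)|\le4\,\mathbb E\|\hat v-v\|^2/\|v\|^2.\tag{11}$$
By scaling, assume $\|v\|=1$. Put $\epsilon=\hat v-v$, $g=f(\hat v)-f(v)$ and $B=\operatorname{diag}(1,0)-f(v)I$. Then $\|B\|\le1$, $\|Bv\|\le1/2$ and $\langle v|B|v\rangle=0$. Expanding $g\|\hat v\|^2=\langle\hat v|B|\hat v\rangle$ gives
$$g-2\operatorname{Re}\langle v|B|\epsilon\rangle=\langle\epsilon|B|\epsilon\rangle+g\,(1-\|\hat v\|^2).$$

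If $\|\epsilon\|\ge1$, the left side has modulus at most $1+\|\epsilon\|\le2\|\epsilon\|^2$.

If $\|\epsilon\|<1$, then $|g|$ is at most the trace distance between the normalized states. This equals the distance from $v$ to the line spanned by $\hat v$, which is at most $\|\epsilon\|$. Also $|1-\|\hat v\|^2|\le3\|\epsilon\|$. So the right side has modulus at most $4\|\epsilon\|^2$.

The linear term has mean zero, and (11) follows.

*Total error.* Suppose an update receives an exactly distributed input. Multiply (11) by $\mu=\|v\|^2$ and sum over pairs. The total variation error of the update is at most four times the sum over $y$ of the variances of the averaged estimates. By (10), this is at most $\delta/(2t)$.

Rounding the coin's bias to $O(\log(t/\delta))$ bits adds at most $\delta/(2t)$ and makes the time bound hold in the worst case. The updates use independent randomness, and Markov kernels do not increase total variation distance. The total error is therefore at most $\delta$. Finally, $\mathsf H^x\Phi_y$ is zero or a stabilizer vector, so each estimate costs $O^*(C)$. ∎

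### A.8 Proof of Theorem 2

Let $H$ denote binary entropy. For a fixed $\rho\in(0,1/2)$, put $w=\lfloor\rho m\rfloor$ and $M=\binom mw$. Then $M=2^{H(\rho)m}$ up to polynomial factors, and $\Delta_{m,w}$ has fidelity $M\nu^{2m}\tau^{2w}$ with $h^{\otimes m}$.

*First bound.* Take $\rho=2^{-11}$, $m=\lfloor t/(1+H(\rho))\rfloor$ and $\Theta=\Delta_{m,w}\otimes h^{\otimes(t-m)}$. Then $2^{t-m}=O^*(M)$, so Lemma 1 gives $C=M$. Hence $C/F=\nu^{-2m}\tau^{-2w}$. Its exponent per T gate is at most
$$\frac{\log_2\xi+2\rho\log_2(1/\tau)}{1+H(\rho)}<\frac{0.228447+0.001242}{1.006075}<0.22831.$$
Proposition 2 gives the result.

*Second bound.* Pad the normal form with identity operators so that $t=3m$, and take $\Theta=\Delta_{m,w}^{\otimes3}$. We show that $C=M^{\omega'}$ is achievable for any fixed $\omega'>\omega$.

The amplitudes of a stabilizer vector have the form $c\,i^{Q(z)}$ on an affine subspace and vanish elsewhere, where $Q$ is an integer polynomial of degree at most two (Dehaene and De Moor, 2003). Split $z$ into three blocks of length $m$. The subspace is then given by an equation $B_1z_1+B_2z_2+B_3z_3=\beta$ over $\mathbb F_2$. The phase $i^{Q(z)}$ is a product of three factors, each depending on only two blocks.

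In block $a$, sort the $M$ strings of weight $w$ into buckets according to $B_az_a$. Call a triple of nonempty buckets admissible if their labels sum to $\beta$. Any two buckets determine the third, so the admissible triples can be listed in time $O^*(M^2)$.

The sum over one admissible triple is the trace of a product of three matrices. If the buckets have sizes $n_1,n_2,n_3$, cut these matrices into squares whose side is the smallest size. The trace then takes
$$O\big(M^{\omega'-2}(n_1n_2+n_1n_3+n_2n_3)\big)$$
operations. Each pair of buckets lies in at most one admissible triple, so the total is $O(M^{\omega'})$. The exponent $\omega$ is the same over $\mathbb Q$ as over $\mathbb C$ (Bürgisser, Clausen and Shokrollahi, 1997, Chapter 15). We may therefore recurse on one fixed rational bilinear algorithm, and all numbers have polynomial length.

It follows that $C/F=M^{\omega'-3}\xi^t\tau^{-6w}$. Suppose $\omega\le9/4$, and take $\omega'=2.2501$ and $\rho=2^{-10}$. The exponent per T gate is at most
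$$\log_2\xi+2\rho\log_2(1/\tau)-(1-\omega'/3)H(\rho)<0.228447+0.002484-0.002793<0.22814.$$
Proposition 2 completes the proof. ∎
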